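\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Factor-groups of groups of unitaries]
{On factor-groups of closed subgroups of the unitary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a one-page proof of the theorem of Gao and Pestov that each abelian
Polish group is a topological factor-group of a closed abelian subgroup of the
unitary group $U_\infty$, and deduce their Borel reducibility theorem. The
subgroup consists of weighted integer sequences in $\ell_2$, and the
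factor-homomorphism is the sum of a series. In a supplementary section the same
idea is adapted to non-abelian Polish groups.
\end{abstract}

\maketitle

\section{Introduction}

A topological group may be universal for a class of groups by containing all of
them, or by mapping onto all of them. Gao and Pestov \cite{GP} studied the
weaker property in which one first passes to a subgroup and then to a
\emph{topological factor-group}, that is, to the image under a continuous open
homomorphism. Let $U_\infty$ be the unitary group of the separable
infinite-dimensional complex Hilbert space, with the strong operator topology.
The purpose of this note is a direct proof of their result.

\medskip
\noindent{\bf Theorem \ref{univ}} (Gao--Pestov){\bf .}
{\it Each abelian Polish group is a topological factor-group of a closed abelian
subgroup of $U_\infty$.}
\medskip

The interest of this property lies in descriptive set theory. A \emph{Borel
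$G$-space} is a standard Borel space $X$ with a Borel action of a Polish group
$G$, and $E^X_G$ is its orbit equivalence relation. One writes $E\leq_B F$ if $E$
is the preimage of $F$ under a Borel map between the underlying spaces. The main
application in \cite{GP} is the following.

\medskip
\noindent{\bf Theorem \ref{main}} (Gao--Pestov){\bf .}
{\it For each Borel $G$-space $X$, with $G$ abelian Polish, one has
$E^X_G\leq_B E^Y_{U_\infty}$ for some Borel $U_\infty$-space $Y$.}
\medskip

We know of two earlier proofs of Theorem \ref{univ}. The original one presents
$G$ as a factor-group of a completed free abelian group with the Graev metric.
That group is placed in a free Banach space by the Tkachenko--Uspenskij theorem
\cite{T,U91}, which rests on the integer value property of the transportation
problem. It is then lifted to $\ell_1$, and $\ell_1$ is represented by means of
a positive definite function. The second proof, due to Uspenskij \cite{U08},
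passes through the stronger result that free abelian topological groups embed in
unitary groups. It uses the Tkachenko--Uspenskij theorem as well, together with
the Bartle--Graves selection theorem.

The proof below uses no free objects, no transportation theory and no selection
theorem. We write down a closed subgroup of $\ell_2$ and map it onto $G$ by a
series, whose convergence comes from the inequality $\abs k\leq k^2$ for
integers (Section \ref{integer}). Hilbert space in turn acts by multiplication
operators on a Gaussian space (Section \ref{gauss}). These two steps are the
whole proof of Theorem \ref{univ}. Section \ref{borel} treats Borel actions.

There are two by-products, which we have not found in the literature. First, the
argument works in every $\ell_p$, $1\leq p<\infty$, and so settles the $\ell_p$
case of the question that closes \cite{GP}. Second, in Section \ref{nonab} we
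adapt it to show that \emph{every} Polish group is a topological factor-group of
a closed subgroup of $U_\infty$. This question is raised in \cite{GP}, and is
recorded as an open problem of Kechris in \cite{U08,PU}. The rest of the paper
does not depend on Section \ref{nonab}.

Sections \ref{integer} and \ref{gauss} use two textbook facts about Polish groups
(see \cite[Chapter 1]{BK}). An abelian Polish group has a compatible complete
invariant metric. A subgroup of a Polish group which is Polish in the relative
topology is closed. All the spaces $\ell_p$ are real.

\section{Groups of integer sequences}\label{integer}

The successive approximation in the next proof is the classical one, by which a
separable Banach space is shown to be a factor-space of $\ell_1$; it is used for
that purpose in \cite{GP}. Here we apply it to the group itself. Subgroups of
Banach spaces with discrete coordinates are a familiar source of examples
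\cite{ADG}, and countably many generators of prescribed sizes are used in
\cite{PU} to build a projectively universal group. Only the case $p=2$ is needed
for Theorem \ref{univ}.

\begin{theorem}\label{lp}
Let $1\leq p<\infty$. Each abelian Polish group $G$ is a topological
factor-group of a closed subgroup of $\ell_p$.
\end{theorem}

\begin{proof}
Take a compatible complete invariant metric on $G$, and let $\abs g$ be the
distance from $g$ to $0$. Let $(g_n)_{n\geq1}$ list a countable dense subset of
$G$, each element infinitely often. Put $w_n=\abs{g_n}+2^{-n}$ and
\[
\Lambda=\{x\in\ell_p\colon x_n=k_nw_n^{1/p}\text{ with }k_n\in\Z
\text{ for all }n\}.
\]
This is a closed subgroup of $\ell_p$. Since the $k_n$ are integers, every
$x\in\Lambda$ satisfies
\[
\sum_n\abs{k_ng_n}\leq\sum_n\abs{k_n}\,w_n\leq\sum_n\abs{k_n}^pw_n=\norm x^p.
\]
Hence $\pi(x)=\sum_nk_ng_n$ converges and defines a homomorphism
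$\pi\colon\Lambda\to G$ with $\abs{\pi(x)}\leq\norm x^p$.

Given $g\in G$ and $\e>0$, take $n_0$ with $2^{-n_0}<\e$ and put $r_0=g$. By
density, choose recursively $n_0<n_1<n_2<\cdots$ so that
$r_j=r_{j-1}-g_{n_j}$ satisfies $\abs{r_j}<2^{-j}\e$ for $j\geq1$. Then
$g=\sum_{j\geq1}g_{n_j}$, and
\[
\sum_{j\geq1}w_{n_j}\leq\sum_{j\geq1}
\bigl(\abs{r_{j-1}}+\abs{r_j}+2^{-n_j}\bigr)<\abs g+3\e.
\]
Setting $k_n=1$ for $n=n_1,n_2,\ldots$ and $k_n=0$ otherwise, we get
$x\in\Lambda$ with $\pi(x)=g$ and $\norm x^p<\abs g+3\e$. Thus $\pi$ maps
$\{x\in\Lambda\colon\norm x^p<t\}$ onto $\{g\in G\colon\abs g<t\}$ for every
$t>0$. So $\pi$ is continuous, open and onto.
\end{proof}

\section{Gaussian variables and subgroups of $U_\infty$}\label{gauss}

The following fact is classical (cf.\ \cite{Sch,Meg}), and so is its proof.

\begin{proposition}\label{embed}
The additive group of $\ell_2$ is isomorphic to a closed subgroup of $U_\infty$.
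\end{proposition}

\begin{proof}
Let $\mu$ be the product of countably many standard Gaussian measures on $\R$.
The coordinate functions $\xi_n$ are independent and orthonormal in $L^2(\mu)$.
For $x\in\ell_2$, the sum $\sum_nx_n\xi_n$ is therefore a centred Gaussian
variable of variance $\norm x^2$. The functions $v_x=\exp(i\sum_nx_n\xi_n)$
satisfy $v_{x+y}=v_xv_y$ and
\begin{equation}\label{kernel}
\langle v_x,v_y\rangle=\int v_{x-y}\,d\mu=e^{-\norm{x-y}^2/2}.
\end{equation}
Let $T_x$ be the unitary operator of multiplication by $v_x$ on $L^2(\mu)$. Then
$x\mapsto T_x$ is a homomorphism, and for bounded $f$
\[
\norm{T_x1-1}_2^2=2-2e^{-\norm x^2/2},\qquad
\norm{T_xf-f}_2\leq\norm f_\infty\norm{T_x1-1}_2.
\]
Bounded functions are dense in $L^2(\mu)$, so $T_x\to I$ strongly if and only if
$x\to0$. The homomorphism is thus a topological embedding. Its image is Polish,
hence closed.
\end{proof}

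Theorem \ref{lp} with $p=2$ and Proposition \ref{embed} together give the
result.

\begin{theorem}[Gao--Pestov]\label{univ}
Each abelian Polish group is a topological factor-group of a closed abelian
subgroup of $U_\infty$. \qed
\end{theorem}

The groups $\ell_1$, $C([0,1])$ and $L^0(X,U(1))$, which are shown in \cite{GP}
to have the same universality property, are covered at the same time. For
$\ell_1$, take $p=1$ in Theorem \ref{lp}. The space $C([0,1])$ contains $\ell_2$
by the Banach--Mazur theorem. Finally, a standard non-atomic probability space
$X$ is isomorphic to $(\R^\N,\mu)$, and by \eqref{kernel} the map $x\mapsto v_x$
embeds $\ell_2$ as a closed subgroup in the group $L^0(X,U(1))$ of unimodular
functions with convergence in measure.

\section{Borel actions}\label{borel}

As in \cite{GP}, we pass from groups to actions by Mackey's induced action
\cite[Theorem 2.3.5]{BK}. We include the argument.

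\begin{proposition}[Mackey]\label{mackey}
Let $K$ be a closed subgroup of a Polish group $H$, and let $\pi$ be a continuous
homomorphism of $K$ onto a Polish group $G$. For each Borel $G$-space $X$ there
is a Borel $H$-space $Y$ with $E^X_G\leq_B E^Y_H$.
\end{proposition}

\begin{proof}
By \cite[Theorem 12.17]{Ke} there is a Borel map $s\colon H\to H$, constant on
left cosets of $K$, with $s(h)\in hK$. We may assume $s=1$ on $K$. Put
$Y=\{t\in H\colon s(t)=t\}\times X$ and
\[
h\cdot(t,x)=\bigl(s(ht),\ \pi(s(ht)^{-1}ht)\cdot x\bigr).
\]
Since $s(h's(ht))=s(h'ht)$, this is a Borel action. We have
$h\cdot(1,x)=(1,y)$ exactly when $h\in K$ and $\pi(h)\cdot x=y$. So
$x\mapsto(1,x)$ is a reduction.
\end{proof}

Applying this to Theorem \ref{univ}, we obtain the main theorem of \cite{GP}.

\begin{theorem}[Gao--Pestov]\label{main}
For each Borel $G$-space $X$, with $G$ abelian Polish, one has
$E^X_G\leq_B E^Y_{U_\infty}$ for some Borel $U_\infty$-space $Y$. \qed
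\end{theorem}

For a Polish group $H$, let $\mathcal F(H)$ be the Effros Borel space of its
closed subsets, on which $H$ acts by translations. Gao and Pestov proved the
next statement for $p=1$, and asked about $p>1$ and about $c_0$. We do not treat
$c_0$.

\begin{corollary}
Let $1\leq p<\infty$. Then $E^X_G\leq_B E^{\mathcal F(\ell_p)}_{\ell_p}$ for each
abelian Polish group $G$ and each Borel $G$-space $X$.
\end{corollary}

\begin{proof}
By Theorem \ref{lp}, $X$ is a Borel $\Lambda$-space with the same orbits, for a
closed subgroup $\Lambda$ of $\ell_p$. By the Becker--Kechris universal space
theorem \cite[Theorem 2.6.1]{BK}, there is an equivariant Borel injection
$x\mapsto(F_m(x))_{m\geq1}$ of $X$ into $\mathcal F(\Lambda)^\N$. The closed set
\[
C(x)=(\{0\}\times\Lambda)\cup\bigcup_{m\geq1}(\{m\}\times F_m(x))
\subseteq\R\times\ell_p\cong\ell_p
\]
is a Borel function of $x$. If $(t,z)+C(x)=C(y)$, then looking at the points with
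least first coordinate gives $t=0$ and $z\in\Lambda$, and then $z\cdot x=y$.
Conversely, $z\cdot x=y$ implies $(0,z)+C(x)=C(y)$.
\end{proof}

\section{A supplement: non-abelian groups}\label{nonab}

In Section \ref{integer}, distances in $G$ were dominated by \emph{squares} of
distances in $\ell_2$. Along orthogonal steps these squares add up, just as the
triangle inequality in $G$ requires. This does not depend on commutativity, once
translations of $\Lambda$ are replaced by isometries of a suitable subset of
$\ell_2$. We build that subset by the back-and-forth method of Urysohn and
Fra\"\i ss\'e, gluing along gated subsets in the sense of \cite{DS}. Uspenskij
\cite[Section 4]{U08} proposed to approach the problem through isometry groups
of subsets of $L^1$, and the representation of an isometry group used below is
his \cite{U04}.

Fix a Polish group $G$, a compatible left-invariant metric $d$ on $G$, and a
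countable dense subgroup $\Gamma$. A \emph{configuration} is a finite non-empty
set $A\subseteq\ell_2$ with a labelling $\phi\colon A\to\Gamma$ such that
\[
d(\phi(a),\phi(b))\leq\norm{a-b}^2\qquad(a,b\in A).
\]
For a finite non-empty set $B$, let $P_B$ be the orthogonal projection onto the
affine hull of $B$. Write $B\leq A$ if $B\subseteq A$, the labelling of $B$ is
inherited from $A$, and $P_B(A)\subseteq B$. This relation is transitive, because
$P_C=P_CP_B$ when $C\subseteq B$. A \emph{partial isometry} of $A$ is a bijective
isometry $f\colon B\to C$ with $B,C\leq A$. It is a \emph{$g$-map}, where
$g\in\Gamma$, if $\phi(fb)=g\phi(b)$ for all $b\in B$.

\begin{lemma}\label{glue}
Let $f\colon B\to C$ be a partial isometry of a configuration $A$, let
$g\in\Gamma$, and put $\e=\max_{b\in B}d(g\phi(b),\phi(fb))$. There are a
configuration $A'\geq A$ and a $g$-map $F$ of $A'$, with domain $A$, such that
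$\norm{Fb-fb}^2=\e$ for all $b\in B$.
\end{lemma}

\begin{proof}
Choose a unit vector $e$ orthogonal to $A$, and a linear isometry
$J\colon\ell_2\to\ell_2$ whose range is orthogonal to $A$ and to $e$. Write
$P=P_B$, and for $a\in A$ put
\[
Fa=f(Pa)+J(a-Pa)+\sqrt\e\,e.
\]
By the Pythagorean theorem $F$ is an isometry. Clearly $Fb-fb=\sqrt\e\,e$ for
$b\in B$. For $a,x\in A$, left invariance of $d$ gives
\begin{align*}
d(g\phi(a),\phi(x))
&\leq d(\phi(a),\phi(Pa))+d(g\phi(Pa),\phi(fPa))+d(\phi(fPa),\phi(x))\\
&\leq\norm{a-Pa}^2+\e+\norm{fPa-x}^2=\norm{Fa-x}^2.
\end{align*}
Hence the rule $\phi(Fa)=g\phi(a)$ agrees with the old labelling on
$A\cap F(A)$. It makes $A'=A\cup F(A)$ a configuration, the inequality for two
points of $F(A)$ being again a consequence of left invariance.

We have $P_A(Fa)=f(Pa)\in A$, so $A\leq A'$. For $x\in A$, the point
$y=P_Cx+\sqrt\e\,e$ equals $F(f^{-1}P_Cx)$ and so lies in $F(A)$. The vector
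$x-y$ is orthogonal to all differences of points of $C$ and to the range of $J$,
hence to all differences of points of $F(A)$. Thus $P_{F(A)}x=y$, and
$F(A)\leq A'$.
\end{proof}

\begin{theorem}\label{all}
Each Polish group $G$ is a topological factor-group of a closed subgroup of
$U_\infty$.
\end{theorem}

\begin{proof}
Start from $A_0=\{0\}$ with $\phi(0)=1$, and build configurations
$A_0\leq A_1\leq\cdots$, each obtained from the preceding one by Lemma
\ref{glue}. At each stage there are countably many pairs $(f,g)$ to which the
lemma applies, and by transitivity they remain available at later stages. By a
diagonal enumeration we arrange that every pair which ever appears is treated
infinitely often. Put $M=\bigcup_mA_m$.

For a $g$-map the lemma has $\e=0$, so every $g$-map of some $A_n$ extends to
$g$-maps with domain $A_m$ for arbitrarily large $m$. The inverse of a $g$-map is
a $g^{-1}$-map. Extending a map and its inverse in turn, we see that every
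$g$-map extends to an isometry $u$ of $M$ onto itself with
\begin{equation}\label{cover}
\phi(ux)=g\phi(x)\qquad(x\in M).
\end{equation}
Let $K_0$ be the group of all isometries $u$ of $M$ onto itself which satisfy
\eqref{cover} for some $g\in\Gamma$, with the topology of pointwise convergence.
Then $\pi(u)=g=\phi(u0)$ is a homomorphism $K_0\to\Gamma$. It is continuous,
since $d(\pi(u),1)\leq\norm{u0}^2$.

The sets
\[
V_{m,\delta}=\{u\in K_0\colon\norm{ua-a}^2<\delta\text{ for all }a\in A_m\},
\qquad m\geq0,\ \delta>0,
\]
form a base at the identity of $K_0$. Suppose that $g\in\Gamma$ satisfies
$d(g\phi(a),\phi(a))<\delta$ for all $a\in A_m$. The treatment of the pair
$(\mathrm{id}_{A_m},g)$ produced a $g$-map $F$ with $\norm{Fa-a}^2<\delta$ on
$A_m$. Extending $F$ to $M$, we get $g\in\pi(V_{m,\delta})$. These $g$ form a
neighbourhood of $1$ in $\Gamma$, and they exhaust $\Gamma$ as
$\delta\to\infty$. So $\pi$ is open and onto.

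Let $\mathcal H$ be the closed linear span of the vectors $v_x$, $x\in M$, from
Section \ref{gauss}. By \eqref{kernel}, each $u\in K_0$ determines a unitary
operator $v_x\mapsto v_{ux}$ on $\mathcal H$, and
$\norm{v_{ux}-v_x}^2=2-2e^{-\norm{ux-x}^2/2}$. Thus $K_0$ is a topological
subgroup of $U(\mathcal H)$, and hence of $U_\infty$.

It remains to pass to closures, as in \cite[Section 2]{PU}. Let $K$ and
$\overline N$ be the closures in $U_\infty$ of $K_0$ and of $N=\ker\pi$. Then
$\overline N$ is normal in $K$, and $K_0\cap\overline N=N$. For open
$V\subseteq K$ one has $V\overline N=VN$, whence
$K_0\cap V\overline N=(K_0\cap V)N$. Therefore $\Gamma\cong K_0/N$ is a dense
topological subgroup of the Polish group $K/\overline N$. A Polish group is the
completion of any of its dense subgroups in the two-sided uniformity, so
$K/\overline N\cong G$.
\end{proof}

With Proposition \ref{mackey}, this removes the word ``abelian'' from Theorem
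\ref{main}.

\begin{corollary}
The orbit equivalence relation of any Borel action of a Polish group is Borel
reducible to that of a Borel action of $U_\infty$. \qed
\end{corollary}

\begin{thebibliography}{99}

\bibitem{ADG} F.D. Ancel, T. Dobrowolski and J. Grabowski,
{\it Closed subgroups in Banach spaces,}
Studia Math. {\bf 109} (1994), 277--290.

\bibitem{BK} H. Becker and A.S. Kechris,
The Descriptive Set Theory of Polish Group Actions,
London Math. Soc. Lecture Note Ser. {\bf 232}, Cambridge University Press, 1996.

\bibitem{DS} A.W.M. Dress and R. Scharlau,
{\it Gated sets in metric spaces,}
Aequationes Math. {\bf 34} (1987), 112--120.

\bibitem{GP} S. Gao and V. Pestov,
{\it On a universality property of some abelian Polish groups,}
Fund. Math. {\bf 179} (2003), 1--15. We refer to the version
arXiv:math/0205291.

\bibitem{Ke} A.S. Kechris,
Classical Descriptive Set Theory,
Graduate Texts in Math. {\bf 156}, Springer, 1995.

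\bibitem{Meg} M.G. Megrelishvili,
{\it Reflexively but not unitarily representable topological groups,}
Topology Proc. {\bf 25} (2000), 615--625.

\bibitem{PU} V.G. Pestov and V.V. Uspenskij,
{\it Projectively universal countable metrizable groups,}
arXiv:1409.4108.

\bibitem{Sch} I.J. Schoenberg,
{\it Metric spaces and positive definite functions,}
Trans. Amer. Math. Soc. {\bf 44} (1938), 522--536.

\bibitem{T} M.G. Tkachenko,
{\it On completeness of free abelian topological groups,}
Soviet Math. Dokl. {\bf 27} (1983), 341--345.

\bibitem{U91} V.V. Uspenskij,
{\it Free topological groups of metrizable spaces,}
Math. USSR-Izvestiya {\bf 37} (1991), 657--680.

\bibitem{U04} V.V. Uspenskij,
{\it On unitary representations of groups of isometries,}
in: Contribuciones Matem\'aticas. Homenaje al Profesor Enrique Outerelo
Dom\'\i nguez, Editorial Complutense, Madrid, 2004, 385--389.

\bibitem{U08} V.V. Uspenskij,
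{\it Unitary representability of free abelian topological groups,}
Appl. Gen. Topol. {\bf 9} (2008), 197--204; arXiv:math/0604253.

\end{thebibliography}
\end{document}
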